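\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\Rec}{\mathsf{Rec}}
\newcommand{\Con}{\mathsf{Con}}
\newcommand{\Split}{\mathsf{Split}}
\newcommand{\Chk}{\mathsf{Check}}
\newcommand{\Desc}{\mathsf{Desc}}
\newcommand{\sol}{\mathrm{sol}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}

\title{Pseudodeterministic Construction of Primes\\ on Every Input Length in Time $2^{\widetilde O(\sqrt n)}$}
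\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chen, Lu, Oliveira, Ren and Santhanam proved that every dense property decidable in polynomial time, such as primality, has a polynomial-time pseudodeterministic construction on infinitely many input lengths. They left open whether even subexponential time can be achieved on all lengths.

We answer this question unconditionally. For every such property, a single randomized algorithm outputs a canonical $n$-bit member in time $2^{\sqrt n\,\polylog(n)}$ for \emph{every} $n$, and in polynomial time for infinitely many $n$. The first bound comes from a worst-case result: given any circuit of size $s$ that accepts a $1/s$ fraction of its $n$-bit inputs, a canonical satisfying assignment can be found in time $2^{\sqrt n\,\polylog(s)}$.

The proof uses a hardness-randomness tradeoff whose hitting set is smaller than the list being searched, so that it can be iterated at one input length.
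\end{abstract}

\section{Introduction}

Can two people who never communicate, each tossing their own coins, quickly arrive at the same $n$-bit prime? Each can find \emph{some} prime in polynomial time by testing random integers \cite{AKS}, but their answers will almost surely differ. Gat and Goldwasser \cite{GG} asked for a \emph{pseudodeterministic} construction: a randomized algorithm that, on input $1^n$, returns one fixed $n$-bit prime with high probability. The deterministic method of Lagarias and Odlyzko \cite{LO} takes time $2^{(1/2+o(1))n}$.

Oliveira and Santhanam \cite{OS} gave a pseudodeterministic construction in subexponential time. Chen, Lu, Oliveira, Ren and Santhanam \cite{CLORS} reduced the time to a polynomial. Both results hold for every dense property in $\mathsf P$, and both guarantee an answer only for infinitely many $n$. In \cite{CLORS}, consecutive successful lengths may be exponentially far apart, or more. The authors point out that no subexponential-time construction was known for all lengths.

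The restriction comes from the iterative win-win method, and it persists in recent applications such as \cite{RW}. Li \cite{Li} removed it for constructions that have an $\mathsf{NP}$ oracle. Without such an oracle, we know of no published subexponential bound that holds on all lengths, even for primes.

\subsection{Our Results}

\begin{theorem}[Pseudodeterministic Constructions on Every Length]\label{thm:main}
Let $Q\subseteq\bits^*$ be decidable in deterministic polynomial time. Suppose that $Q_n=Q\cap\bits^n$ satisfies $|Q_n|\ge n^{-\rho}2^n$ for a constant $\rho$ and all $n\ge2$. Then there are a probabilistic algorithm $\Con$, a constant $c$, and strings $x_n\in Q_n$ such that:
\begin{enumerate}
\item For every $n\ge2$, $\Con(1^n)$ runs in time $O(2^{\sqrt n(\log n)^c})$ and outputs $x_n$ with probability at least $1-2^{-n}$.
\item For infinitely many $n$, $\Con(1^n)$ outputs $x_n$ within $n^c$ steps with probability at least $1-2^{-n}$.
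\end{enumerate}
\end{theorem}

Stopping $\Con$ after $n^c$ steps, with output $\bot$ if it has not finished, gives the main theorem of \cite{CLORS}. The first item is the new contribution. The second follows by combining it with the bootstrapping step of that paper. The Prime Number Theorem and \cite{AKS} give the following special case.

\begin{corollary}[A Canonical Prime of Every Length]
A randomized algorithm outputs a canonical $n$-bit prime, with high probability, in time $2^{\sqrt n\,\polylog(n)}$ for every $n\ge2$ and in polynomial time for infinitely many $n$.
\end{corollary}

The bound for all lengths needs no uniformity. The property may be given as input.

\begin{theorem}[Canonical Solutions for Dense Circuits]\label{thm:circuit}
There is a probabilistic algorithm with the following guarantee. Its input is an integer $s\ge n\ge2$ and a Boolean circuit $\Phi\colon\bits^n\to\bits$ of size at most $s$ that accepts at least a $1/s$ fraction of its inputs. It runs in time $2^{\sqrt n\,\polylog(s)}$. With probability at least $1-2^{-s}$, it outputs a string $\sol(\Phi,s)\in\Phi^{-1}(1)$ that depends only on $\Phi$ and $s$. Moreover, $\sol(\Phi,s)$ is computable in deterministic space $\poly(s)$.
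\end{theorem}

Such an algorithm has to inspect the circuit. With oracle access alone, $\Omega(2^{n/2})$ queries are necessary \cite{GIPS}.

\subsection{Proof Ideas}

\paragraph{Why earlier arguments skip lengths.}
Suppose we wish to search a long list $L_0$ for a string accepted by $\Phi$. The tradeoff of Chen and Tell \cite{CT}, which builds on \cite{IW,GKR}, turns the history of the exhaustive search into a second list $L_1$. If $\Phi$ rejects all of $L_1$, the history can be learned layer by layer, and the search can be simulated quickly. Otherwise $L_1$ contains a solution. The trouble is that $L_1$ is larger than $L_0$. In \cite{CLORS} this still counts as progress because the strings in $L_1$ are much longer, and this is how control of the length is lost.

\paragraph{Shrinking lists.}
We keep the string length fixed and make the data defining $L_1$ at most half as large as the data defining $L_0$. The sequence $L_0,L_1,L_2,\dots$ then terminates. Now ask whether $\Phi$ accepts a string in \emph{any} of these lists. To answer, we attempt all the learning steps, using a learner that detects its own failures. A failure certifies that the answer is yes. If nothing fails, we have simulated every search and know the answer exactly. Either way, the answer does not depend on our coins.

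\paragraph{From decision to search.}
Our lists come from tensor codewords, whose slices are again tensor codewords. If the answer above is yes, we ask the same question about each of the smaller codewords involved, in a fixed order. We move to the first one with a positive answer. All earlier ones can then be learned, which keeps the cost of evaluating the current codeword from growing during the descent.

\subsection{Technical Overview}

Three ingredients make the lists shrink.

\paragraph{Storing a small part of the history.}
The value of a gate on one candidate string can always be recomputed. We therefore store only the redundant symbols in the encoding of each gate's values. These form a tiny fraction of the encoding, yet they let us multiply encoded arrays locally. The construction interpolates from derivatives along lines, as in multiplicity codes \cite{KSY} and the evaluation algorithms of \cite{BGKM}. It is in the spirit of the link between non-rigid matrices and high-rate codes in \cite{Dvir}. The codes are related to the expander codes with a multiplication property in \cite{DLZ,KT}.

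\paragraph{A generator of nearly linear size.}
The saving would be lost if a stored table of size $T$ gave $\poly(T)$ candidates. Our generator gives $T\cdot2^{\polylog(s)}$. Its reconstruction predicts a table on one subspace from parallel subspaces and then corrects the errors, following \cite{TZS,SU}. We apply this recursively, halving the dimension each time.

\paragraph{Multiplying at high rate.}
A constant loss of rate on each axis would be exponential in the number of axes. We pack many products into one codeword, letting the high-degree part of each overlap its neighbors. The overlap is removed by interpolation in a parameter, as in Bini's conversion of approximate bilinear algorithms to exact ones \cite{Bini}. Our use of tensor codes and of re-encoding one axis at a time draws on \cite{Meir,RR}.

\paragraph{Further remarks.}
We do not obtain polynomial time on all lengths. With $m$ axes, we pay $2^{\Omega(n/m)}$ for brute force along one axis and $2^{m\,\polylog(s)}$ for local operations across all axes. These costs balance near $m=\sqrt n$. As in \cite{CLORS}, the property must have a deterministic test.

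\section{Preliminaries}

\subsection{Parameters}

Logarithms are in base $2$. Except when discussing Theorem~\ref{thm:main}, we fix $n,s,\Phi$ as in Theorem~\ref{thm:circuit}. By increasing $s$, we may assume that it exceeds a large absolute constant. We say that $\Phi$ \emph{avoids} a set if it rejects every string in the set. Put
\[
d=\lceil(\log n)/2\rceil,\qquad w=2^d,\qquad\text{so that }\sqrt n\le w<2\sqrt n .
\]
A quantity is \emph{small} if it is at most $2^{(\log s)^{O(1)}}$. It is \emph{feasible} if it is at most $2^{\sqrt n(\log s)^{O(1)}}$. The implied constants are absolute. A small quantity raised to the power $O(d)$ is small, and raised to the power $O(w)$ it is feasible. Feasible quantities are at most $2^s$.

A linear or bilinear map is \emph{explicit} if its coefficients can be computed deterministically from $n$, $s$ and its indices in feasible time, and also, possibly by another algorithm, in space $\poly(s)$. Linear systems of feasible size over our fields can be solved within either bound \cite{BGH}. In particular, interpolation, substitution and polynomial division in feasible dimension give explicit maps, as do compositions of $O(d)$ such maps.

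\subsection{Finite Fields and Codes}

For a power of two $p$, chosen in Section~\ref{sec:code}, let $\K=\F_p$ and $\F=\F_{p^2}$. Fix $\zeta\in\F$ with $\zeta^p+\zeta=1$. Then $\F=\K\oplus\zeta\K$. The trace $\Tr\colon\F\to\F_2$ is applied to vectors coordinatewise. Every $\F_2$-linear functional on $\F^N$ is the trace of an $\F$-linear functional. We write $\odot$ for the coordinatewise product.

For a linear code $C\subseteq\F^U$, the tensor power $C^{\otimes k}$ consists of the arrays in $\F^{U^k}$ all of whose axis-parallel lines lie in $C$. We set $C^{\otimes0}=\F$. Applying a linear functional along one axis maps $C^{\otimes k}$ to $C^{\otimes(k-1)}$. Applying a linear map $\F^U\to C$ along one axis maps $C^{\otimes k}$ to itself.

We use two standard decoding facts. First, Justesen codes \cite{Jus} are explicit binary linear codes of constant rate, decodable in polynomial time from a constant fraction $c_0>0$ of errors. Second, a polynomial over $\F$ in $j$ variables, of total degree at most $p/10$, can be recovered in time $\poly(p^{j+1})$ from a table of its values on $\K^j$ with at most a $1/10$ fraction of errors. (For each point, decode every line through it and take a majority.)

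\subsection{The Bootstrapping Step of Chen et al.}

We need the next result only for the second item of Theorem~\ref{thm:main}. For a constant $\kappa$, a \emph{$(T,h)$-program} for a string $z$ is a Turing machine with description length and space at most $\kappa\log T$ that decides the wiring of a circuit of size $T$ and depth at most $h$. The circuit must print $z$ on the all-ones input. Thus $z$ can be computed from the program in time $\poly(T)$.

\begin{theorem}[{\cite[Theorem 3.1 and the proof of Theorem 1.1]{CLORS}}]\label{thm:step}
Let $Q$ be as in Theorem~\ref{thm:main}. For every sufficiently large constant $\kappa$ there is an integer $c$ such that the following holds. Suppose we are given a $(T,h)$-program for $z\in\bits^n$ and an integer $M$, where $n,h\le T$ are sufficiently large and $\max(n,c\log T)\le M\le T^{1/c}$.
\begin{enumerate}
\item In time $\poly(\log T)$ we can deterministically compute a $(T^c,\,ch\log T+M^c)$-program for a string $z'\in\bits^M$.
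\item A randomized algorithm running in time $(h+n)M^c$ outputs $z$ or $\bot$ with probability at least $1-2^{-M}$. If $z'\notin Q$, it outputs $z$ with probability at least $1-2^{-M}$.
\end{enumerate}
\end{theorem}

Here $z'$ is the first member of $Q$ in the hitting set of \cite{CLORS}, or a default string if there is none. The algorithm in the second item is their reconstruction.

\section{Pseudodeterministic Constructions on Every Input Length}

We derive our results from the following code, which is constructed in Section~\ref{sec:code}.

\begin{theorem}[A Code with Local Multiplication and Reconstruction]\label{thm:code}
There are a small integer $\Omega$, a field $\F$ as above of small size greater than $s$, sets $I\subseteq I^+\subseteq U$ of feasible size, and a linear code $C\subseteq\F^U$ with the following properties. Put $\eps=1/(4s^9\Omega)$.
\begin{description}
\item[(Rate.)] We have $|I|\ge2^w$, $|I|\ge(1-\frac1{2s})|U|$ and $|I^+\setminus I|\le\eps|I|$. There is an explicit linear map $\Enc\colon\F^{I^+}\to C$ with $\Enc(y)|_{I^+}=y$.

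\item[(Multiplication.)] There is an explicit linear map $E\colon\F^I\to\F^{I^+}$ with $(Ey)|_I=y$. For each $\theta\in\F\setminus\{0\}$ there are an explicit bilinear map $M_\theta\colon\F^{I^+}\times\F^{I^+}\to\F^U$ and an explicit linear map $\Dec_\theta\colon\F^U\to\F^I$. Each coordinate of $M_\theta$ has a small number of monomials. For all $y,y'\in\F^I$ we have $M_\theta(Ey,Ey')\in C$ and
\begin{equation}\label{eq:mult}
\Dec_\theta M_\theta(Ey,Ey')=y\odot y'+\sum_{i=1}^{2d+2}\theta^i\,\Gamma_i(y,y'),
\end{equation}
where the $\Gamma_i$ are bilinear and do not depend on $\theta$.

\item[(Reconstruction.)] There is an explicit list $\cL$ of at most $\Omega|I|$ linear maps $\F^U\to\F^n$. Write $H(c)=\{\Tr(\Lambda c):\Lambda\in\cL\}$. Given $\Phi$, we can sample in feasible time a small set $V\subseteq U$ and a deterministic feasible-time procedure $\Rec$. For each fixed $c\in C$, with probability at least $1-2^{-s^2}$, all of the following hold:
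\begin{enumerate}
\item[(R1)] $\Rec(c|_V)\in\{c,\bot\}$;
\item[(R2)] if $\Phi$ avoids $H(c)$, then $\Rec(c|_V)=c$;
\item[(R3)] if $c\ne0$, then $c|_V\ne0$.
\end{enumerate}
\end{description}
\end{theorem}

\subsection{Objects and Their Lists}

An \emph{object of order $k$}, where $0\le k\le w$, is a tuple $X=(X_1,\dots,X_n)$ of elements of $C^{\otimes k}$. A single codeword $Y$ is regarded as the object $(Y,0,\dots,0)$. The list $L(X)\subseteq\bits^n$ consists of
\begin{itemize}
\item the strings $\Tr(X_1(u),\dots,X_n(u))$ for $u\in U^k$, and
\item the strings in $H(c)$, for every axis-parallel line $c$ of every $X_i$.
\end{itemize}
A \emph{batch} is a sequence of objects of the same order. For any sequence of objects, $L$ denotes the union of their lists. An array is \emph{local in} some objects if each of its entries can be computed deterministically in feasible time, given $\Phi$ and oracle access to those objects. Whenever we use this term, the algorithm and its time bound are uniform over the arrays concerned.

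For $k\ge1$, define a batch $\Split(X)$ of order $k-1$. It begins with the $|U|$ \emph{slices} obtained by fixing the last coordinate. It continues with the $n|\cL|$ objects obtained by applying some $\Lambda\in\cL$ along the last axis of some $X_i$. These are local in the slices. We have
\begin{equation}\label{eq:split}
L(X)\subseteq L(\Split(X)).
\end{equation}
Indeed, the objects of the second kind account for the lines along the last axis, and the slices account for everything else. To split a batch, we split its members in order.

\subsection{Checking a Batch with a Smaller Batch}

\begin{lemma}[Halving]\label{lem:half}
Let $\cB$ be a batch of $N$ objects of order $k\ge1$, where $N$ is feasible and $N\ge4s^3$. There is a batch $\Chk(\cB)$ of at most $N/2$ objects of order $k$, determined by $\Phi$ and $\cB$, such that:
\begin{enumerate}
\item Each member is local in $\cB$ and the preceding members.
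\item There is a feasible number of codewords in $C^{\otimes k}$, called the \emph{tests} of $\cB$, that are local in $\cB$ and $\Chk(\cB)$. They are all zero if and only if $\Phi$ avoids $L(\cB)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Arranging the candidates.}
By the rate bound, $U$ has $w+1$ disjoint subsets of size $|U|-|I|$. Let $U_0,\dots,U_w$ be their complements, and identify each with $I$. Since $k\le w$, the sets $U_r^k$ cover $U^k$.

An \emph{instance} will be an $n$-tuple of arrays in $\F^{I^k}$. Each array has the form $(T_1\otimes\dots\otimes T_k)Z$, where $Z$ is a component of a member of $\cB$ and the maps $T_j\colon\F^U\to\F^I$ are explicit. All but at most one of the $T_j$ simply select coordinates. The strings of an instance are the traces of its $|I|^k$ entries.

For each $X\in\cB$ we form the following instances. First, restrict $X$ to each $U_r^k$. Next, divide $\cL$ into $\Omega$ groups of $|I|$ maps, repeating maps if necessary. For each component $X_i$, axis $j$, group, and index $r$, form the instance whose $\nu$-th array is obtained from $X_i$ by applying $c\mapsto((\Lambda c)_\nu)_{\Lambda\in\text{group}}$ along axis $j$ and selecting $U_r$ on the other axes. In total there are at most $N(w+1)(1+nk\Omega)\le s^4\Omega N$ instances. Their strings form exactly the set $L(\cB)$.

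\emph{The computation.}
Take an arithmetic circuit over $\F$ that computes $\xi\mapsto\Phi(\Tr\xi)$ on $\F^n$. The identities $\Tr\xi=\sum_i\xi^{2^i}$ and $\mathsf{NAND}(\xi,\xi')=1+\xi\xi'$ give one with $O(s+n\log p)$ gates. Append a gate that squares the output, which does not change its value. There are at most $s^2$ gates, each an input, the constant $1$, an addition, or a multiplication.

For an instance and a gate $g$, let $y_g\in\F^{I^k}$ be the array of values of $g$. This array is local in $\cB$, because one entry can be found by running the circuit. We process the gates in topological order, for all instances together. After gate $g$ is processed, $E^{\otimes k}y_g$ will be local in $\cB$ and the objects created so far.

For the constant gate, $E^{\otimes k}y_g$ is a known pure tensor. An addition gate is a linear combination of at most $s^2$ earlier gates that are not additions. Neither case needs new objects.

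For an input or multiplication gate we claim that
\begin{equation}\label{eq:terms}
y_g=\sum_r(T_{r,1}\otimes\dots\otimes T_{r,k})Z_r ,
\end{equation}
with at most $s$ terms. Here the maps $T_{r,j}\colon\F^U\to\F^I$ are explicit, and each $Z_r\in C^{\otimes k}$ is local in the objects already available. For an input gate this holds by definition. If $g=g'\cdot g''$, put
\[
Z_\theta=M_\theta^{\otimes k}\bigl(E^{\otimes k}y_{g'},E^{\otimes k}y_{g''}\bigr).
\]
Each coordinate of $M_\theta^{\otimes k}$ has a feasible number of monomials, so $Z_\theta$ is local. Applying the multiplication property to pure tensors and extending bilinearly shows two things. First, $Z_\theta\in C^{\otimes k}$. Second, $\Dec_\theta^{\otimes k}Z_\theta$ is a polynomial in $\theta$ of degree at most $(2d+2)k<s$, with constant term $y_g$. Interpolation at $s$ fixed nonzero values of $\theta$ gives \eqref{eq:terms}.

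\emph{The new objects.}
On $I^k$, the array $E^{\otimes k}y_g$ equals $y_g$. It remains to supply its entries that have some coordinate in $I^+\setminus I$.

Fix an instance, a term $r$, an axis $j$, and an index $i\in I^+\setminus I$. Let $Y^0\in C^{\otimes(k-1)}$ result from applying the functional $c\mapsto(ET_{r,j}c)_i$ along axis $j$ of $Z_r$. For $1\le h\le k-1$, obtain $Y^h\in C^{\otimes(k-1)}$ from $Y^{h-1}$ by applying $\Enc\circ E\circ T_{r,j'}$ along the $h$-th remaining axis $j'$. Each step reads $|U|$ entries per output entry. By \eqref{eq:terms}, the sum of the arrays $Y^{k-1}$ over $r$, restricted to $(I^+)^{k-1}$, is the part of $E^{\otimes k}y_g$ whose $j$-th coordinate is $i$.

For fixed $g$ and $h$, the number of codewords $Y^h$ is at most
\[
s^4\Omega N\cdot s\cdot k\cdot\eps|I|\le\frac{N|I|}{4s^3}.
\]
Stack them, $|I|$ at a time, along a new axis indexed by $I$. Pad with zeros and apply $\Enc$ along that axis. This gives a \emph{layer} of at most $N/(4s^3)+1$ elements of $C^{\otimes k}$, which contain the $Y^h$ as slices. Let $\Chk(\cB)$ consist of these layers, ordered by $g$ and then by $h$. There are at most $s^3$ layers, and hence at most $N/4+s^3\le N/2$ objects.

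For an input or multiplication gate, an entry of $E^{\otimes k}y_g$ is now found either by running the circuit or by adding at most $s$ entries of the new objects. Neither method calls the procedure for an earlier gate, so the time bounds do not compound. This proves the first item.

\emph{The tests.}
Take the $s$ codewords $Z_\theta$ of the final squaring gate, for every instance. If $\Phi$ rejects all strings of an instance, both arguments of $M_\theta^{\otimes k}$ are zero, so these codewords vanish. Conversely, if they vanish, then \eqref{eq:terms} shows that the output array is zero.
\end{proof}

\subsection{The Search Algorithm: Proof of Theorem~\ref{thm:circuit}}

\paragraph{Descendants.}
Let $X$ have positive order, and put $\cB_0=\Split(X)$. As long as $\cB_i$ has positive order, set
\[
\cB_{i+1}=\begin{cases}\Chk(\cB_i)&\text{if }|\cB_i|\ge4s^3,\\ \Split(\cB_i)&\text{otherwise.}\end{cases}
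\]
Every batch has at most $4s^3(|U|+n|\cL|)$ members. There are at most $w$ splits, and at most $s$ halvings between consecutive splits. Let $\Desc(X)$ be the concatenation of the batches. It has feasible length, and all its members have smaller order than $X$. It begins with the slices of $X$, and every other member is local in the earlier members.

Call $X$ \emph{live} if $\Phi$ accepts a string in $L(\Desc(X))$. Call an object of order $0$ live if $\Phi$ accepts its one string. We record two consequences of \eqref{eq:split} and Lemma~\ref{lem:half}.
\begin{enumerate}
\item[(D1)] If $\Phi$ accepts a string in $L(X)$, then $X$ is live.
\item[(D2)] An object of positive order is live if and only if some test of a halved batch is nonzero, or $\Phi$ accepts a string of the last batch.
\end{enumerate}
For (D2), note that the list of a batch that is split is contained in the list of the next batch.

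\paragraph{The canonical solution.}
Divide the $n$ input bits into $w$ groups of at most $w$ bits, and fix a surjection $I\to\bits^w$. A point of $I^w$ then specifies an $n$-bit string, with one group of bits per axis, and every string occurs. Each bit is a function of one coordinate, and hence is a pure tensor on $I^w$. Pad each factor with zeros and encode it with $\Enc$. The result is an object $X^{(0)}$ of order $w$ with $L(X^{(0)})=\bits^n$. It is live, and its entries are computable in feasible time.

If $X^{(i)}$ is live and has positive order, then (D1) shows that $\Desc(X^{(i)})$ has a live member. Let $X^{(i+1)}$ be the first one. After at most $w$ steps we reach a live object of order $0$. Its string is $\sol(\Phi,s)$. This definition involves no randomness.

\paragraph{The random choice.}
The algorithm samples $(V,\Rec)$ once. Consider all objects and tests arising in the construction of $\Desc(X^{(i)})$, or of $\Desc(Y)$ for some $Y\in\Desc(X^{(i)})$, for any $i$. This collection is fixed in advance and has feasible size. Since $|U|^w\le2^{s\,\polylog(s)}$, its members have at most $2^{s\,\polylog(s)}$ axis-parallel lines. With probability at least $1-2^{-s}$, properties (R1)--(R3) hold for all these lines. Assume from now on that they do.

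The \emph{sketch} of a codeword $Z\in C^{\otimes k}$ is its restriction to $V^k$, which has feasible size. Objects are sketched componentwise. To recover $Z(u_1,\dots,u_k)$ from the sketch, compute $Z$ on $\{(u_1,\dots,u_j)\}\times V^{k-j}$ for $j=1,\dots,k$ in turn. Step $j$ applies $\Rec$ to $|V|^{k-j}$ lines, and we return $\bot$ if any call does.

For the objects in our collection, this procedure takes feasible time and returns the correct value or $\bot$, by (R1). By (R2), it returns $\bot$ only if $\Phi$ accepts a string in the object's list. Also, a nonzero test has a nonzero sketch. Indeed, (R3) lets us move the coordinates of a nonzero entry into $V$ one at a time while keeping the entry nonzero.

\paragraph{Deciding liveness.}
Suppose we have oracle access to $Y\in\Desc(X^{(i)})$. If $Y$ has order $0$, we evaluate $\Phi$. Otherwise we compute the sketches of the members of $\Desc(Y)$ in order. The slices are read from $Y$. For every other member we run its local algorithm, answering its queries from the earlier sketches. In the same way we compute the sketches of all tests and the strings of the last batch.

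If a recovery ever returns $\bot$, we declare $Y$ live. This is correct, because $\Phi$ then accepts a string in the list of a member of $\Desc(Y)$. If no recovery returns $\bot$, all computed values are correct, and (D2) gives the answer. The procedure uses feasible time and a feasible number of queries to $Y$.

\paragraph{Following the path.}
Suppose we have a procedure that evaluates $X^{(i)}$. We go through $\Desc(X^{(i)})$ in order, sketching each member and deciding whether it is live, until we find $X^{(i+1)}$. When we reach a member, none of the earlier members is live. By (D1), $\Phi$ avoids their lists, so their sketches answer every query correctly. We can therefore evaluate the current member, as the liveness procedure requires.

If $X^{(i+1)}$ is a slice, we evaluate it with the procedure for $X^{(i)}$, with one more coordinate fixed. Otherwise we evaluate it by its local algorithm from the stored sketches, with no calls to the procedure for $X^{(i)}$. So a single feasible bound covers the evaluation time of every $X^{(i)}$, and the whole algorithm runs in feasible time.

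\paragraph{Polynomial space.}
An entry of a layer in Lemma~\ref{lem:half} is a polynomial of degree at most two in entries of earlier layers and in gate values $y_g(u)$. Its coefficients are computable in space $\poly(s)$. A gate value is found by running the circuit on explicit linear combinations of entries of the previous batch. Splitting is an explicit linear operation.

Along any chain of descendants there are only $\poly(s)$ layers, and every index has $\poly(s)$ bits. Thus depth-first recursion computes any entry in space $\poly(s)$. We can then decide liveness by enumerating $L(\Desc(Y))$, and follow the canonical path in the same space. \qed

\subsection{Polynomial Time Infinitely Often: Proof of Theorem~\ref{thm:main}}

Let $\Phi_n$ be a polynomial-time constructible circuit for $Q_n$. Fix a polynomial $s(n)>n$ that bounds both its size and $n^\rho$, and put $y_n=\sol(\Phi_n,s(n))$. We run the iteration of \cite{CLORS}, starting it from $y_n$.

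Since $y_n$ is computable in polynomial space, repeated squaring of the configuration graph gives a logspace-uniform circuit for it of polynomial depth. Hence, for suitable integer constants $a$ and $\kappa$, a $(2^{n^a},n^a)$-program for $y_n$ can be written down in polynomial time. Take $c$ from Theorem~\ref{thm:step}, and let $\beta$ be an integer that is large compared with $a$ and $c$.

From a large starting length $n_0$, define
\[
n_i=n_0^{\beta^i},\qquad \log T_i=c^in_0^a,\qquad h_0=n_0^a,\qquad h_{i+1}=ch_i\log T_i+n_{i+1}^c .
\]
Then $\log T_i\le n_i^{1/3}$ for $i\ge1$, and induction gives $h_i\le n_i^{a+c+1}\le n_{i+1}$. Let $\tau$ be the first index with $n_{\tau+1}>T_\tau^{1/c}$. It exists because $\beta>c$, and it is positive for large $n_0$. By its definition, $T_\tau<n_\tau^{\beta c}$.

For each $i<\tau$, Theorem~\ref{thm:step} applies with $M=n_{i+1}$. Starting from $z_0=y_{n_0}$, it gives $(T_i,h_i)$-programs for strings $z_i\in\bits^{n_i}$, for $0\le i\le\tau$. Start the next such chain at length $n_\tau+1$, and continue indefinitely. The chains are disjoint. In time $\poly(n)$ we can determine whether $n$ is some $n_i$, and if so construct its program.

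Set $x_n=z_i$ if $n=n_i$ and $z_i\in Q$. Otherwise set $x_n=y_n$. On input $1^n$, the algorithm $\Con$ proceeds as follows, halting at its first output.
\begin{enumerate}
\item If $n=n_i$ with $i<\tau$, run the randomized algorithm of Theorem~\ref{thm:step}. If it returns a string in $Q_n$, output that string.
\item If $n=n_i$ with $i\ge1$, compute $z_i$ from its program, and output it if it is in $Q$.
\item Run the algorithm of Theorem~\ref{thm:circuit} on $(\Phi_n,s(n))$.
\end{enumerate}
Step 1 takes polynomial time. Step 2 takes time $\poly(T_i)\le2^{O(n^{1/3})}$, and polynomial time if $i=\tau$. The output is $x_n$ unless Step 1 or Step 3 errs; for $i=0$ this uses $z_0=y_n$. Each of these steps errs with probability at most $2^{-n-1}$. This proves the first item.

In each chain, take the largest $i$ with $z_i\in Q$, which exists because $z_0\in Q$. If $i=\tau$, Step 2 succeeds in polynomial time. Otherwise $z_{i+1}\notin Q$, so Step 1 succeeds with probability at least $1-2^{-n}$. This proves the second item. \qed

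\section{A Generator of Nearly Linear Size with Learning Reconstruction}\label{sec:gen}

For $0\le j\le d$, let $G_j=\K^{2^j}$. For $a=(a_1,\dots,a_j)$, write $a'=(a_1,\dots,a_{j-1})$ and define a vector of length $2^j$ by
\[
u(a)=\bigl(u(a'),\,a_ju(a')\bigr),\qquad u()=(1).
\]
Its coordinates are the multilinear monomials in $a$.

Let $\cP_j(A,B)$ be the space of polynomials $f(X,t,a)$ over $\F$, with $X=(X_1,\dots,X_{2^j})$, that have total degree less than $wp$ in $X$, degree less than $A$ in $t$, and degree less than $B$ in each $a_l$. For $x\in G_j$, the \emph{jet of order $\sigma$} is
\[
J_\sigma f(x)=f(x+\lambda u(a),\lambda,a)\bmod\lambda^\sigma\ \in\ \F[\lambda,a].
\]
Here $a$ is a tuple of formal variables. The jet has degree less than $B+\sigma$ in each $a_l$, and we represent it by its coefficients. For $f\in\cP_j(D,D)$, the \emph{table of $f$} is $(J_{2D}f(x))_{x\in G_j}$. Put $R=\lceil9\log s\rceil$.

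\begin{theorem}[Generator and Reconstruction]\label{thm:gen}
There is a small integer $\Omega^*$, depending only on $s$, with the following property. Let $D\ge w$, and let $p$ be small with $p\ge s^{R+3}(8s)^dD$.
\begin{description}
\item[(Generator.)] There is an explicit list of at most $\Omega^*|G_d|D^{d+1}$ maps from tables to $\bits^n$, each linear over $\F_2$.
\item[(Reconstruction.)] A randomized feasible-time algorithm, given $\Phi$, reads a small number of entries of the table of $f\in\cP_d(D,D)$. The positions read depend only on its coins. If $\Phi$ avoids the generator's output on this table, the algorithm returns the whole table with probability at least $2/3$.
\end{description}
\end{theorem}

It matters that $\Omega^*$ does not depend on $D$ or $p$, since these will be chosen in terms of $\Omega^*$. As $p$ is small and $s$ is large, we have $w\log p\le s$.

\subsection{Technical Tools}

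In this subsection we assume that $w$ and all degree bounds and orders are at most $p/(2^{10}d)$. The lower bound on $p$ ensures this in every application. Put $\delta=2^{-10}$.

\subsubsection{Interpolation Along Lines}

For $x\in G_j$, $t\in\K$ and $a\in\K^j$, define the \emph{value}
\[
f[x,t,a]=f(x+\zeta t\,u(a),t,a).
\]
Let $S_N$ be the set of the first $N$ elements of $\K$.

\begin{lemma}\label{lem:interp}
For $f\in\cP_j(A,B)$ and $x\in G_j$, the following hold via explicit linear maps.
\begin{enumerate}
\item[(a)] Every jet $J_\sigma f(x)$ and every value $f[x,t,a]$ is determined by the at most $p^{j+1}$ jets $J_{A+w}f(x+\mu u(a))$ with $\mu\in\K$ and $a\in\K^j$.
\item[(b)] The jet $J_{A+w}f(x)$ is determined by the at most $p^{j+2}$ values $f[x+\mu u(a),t,a]$ with $\mu\in\K$, $t\in S_{A+w}$ and $a\in S_{B+A+w}^j$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a\in\K^j$, consider the \emph{line polynomial}
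\[
f_{x,a}(\lambda)=f(x+\lambda u(a),\lambda^p+\lambda,a),
\]
whose degree is less than $(A+w)p$. The map $\lambda\mapsto\lambda^p+\lambda$ is additive, vanishes on $\K$, and sends $\zeta t$ to $t$ for $t\in\K$. Therefore, for $\mu,t\in\K$,
\[
f_{x,a}(\mu+\zeta t)=f[x+\mu u(a),t,a],
\]
and $f_{x,a}(\mu+\lambda)\bmod\lambda^\sigma$ is the jet $J_\sigma f(x+\mu u(a))$ evaluated at $a$.

For (a), Hermite interpolation recovers $f_{x,a}$ for every $a\in\K^j$. This gives the values, and interpolation in $a$ gives $J_\sigma f(x)$.

For (b), the $(A+w)p$ points $\mu+\zeta t$ are distinct. So we recover $f_{x,a}$ for every $a\in S_{B+A+w}^j$. This grid is large enough to interpolate $J_{A+w}f(x)$.
\end{proof}

\subsubsection{Error Correction}

The next lemma is an expander decoding argument in the style of \cite{SS}.

\begin{lemma}\label{lem:decode}
Let $f\in\cP_j(A,B)$ and $\sigma=4(A+w)$. From an array that agrees with $J_\sigma f$ on all but a $\delta$ fraction of $G_j$, we can recover $J_\sigma f$ in time $\poly(|G_j|)$. In particular, if $J_\sigma f$ is not identically zero, it is nonzero on more than a $\delta$ fraction of $G_j$.
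\end{lemma}

\begin{proof}
Consider a line $x+\K u(a)$ on which fewer than $p/4$ entries are wrong. The received jets define a residue $r$ modulo $(\lambda^p+\lambda)^\sigma$. By linear algebra, find polynomials $e\ne0$ and $g$ with
\[
\deg e\le\sigma p/4,\qquad\deg g<\sigma p/2,\qquad g\equiv er\pmod{(\lambda^p+\lambda)^\sigma}.
\]
One solution takes $e$ to be the product of $(\lambda-\mu)^\sigma$ over the wrong positions, and $g=ef_{x,a}$. For any solution, $g-ef_{x,a}$ has degree less than $\sigma p/2$ and at least $3\sigma p/4$ zeros with multiplicity. Hence $g/e=f_{x,a}$.

One round of decoding applies this procedure to all such lines. For each $x$, this proposes a value of $J_\sigma f(x)$ at every $a\in\K^j$. We then decode each coefficient of $\lambda$ as a polynomial in $a$, of total degree at most $j(B+\sigma)\le p/10$. The result at $x$ is correct if at most $1/10$ of its lines were decoded wrongly.

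Let $\gamma\le\delta$ be the fraction of wrong entries before the round, and let $\gamma(x,a)$ be the fraction on $x+\K u(a)$. Index the characters of $G_j$ by $\xi\in G_j$. Averaging along $u(a)$ annihilates the character $\xi$ unless $\xi\cdot u(a)=0$. For $\xi\ne0$, the expression $\xi\cdot u(a)$ is a nonzero multilinear polynomial in $a$, so it vanishes with probability at most $j/p$. Parseval's identity gives
\[
\Ex_{x,a}[\gamma(x,a)^2]\le\gamma^2+\gamma j/p .
\]
By two applications of Markov's inequality, the fraction of wrong entries after the round is at most $160\gamma(\gamma+j/p)\le\gamma/2$. After $\log|G_j|+1$ rounds there are none. The time bound follows from $p^{j+1}\le|G_j|$.
\end{proof}

\subsubsection{Restriction to Subspaces of Half the Dimension}

For $j\ge1$, write $G_j=G_{j-1}\times G_{j-1}$. For $\alpha\in\K$ and $b\in G_{j-1}$, let
\[
\Pi(\alpha,b)=\{(x,\alpha x+b):x\in G_{j-1}\}.
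\]

\begin{lemma}\label{lem:restrict}
Let $f\in\cP_j(D,D)$, and fix $\alpha$ and $b$. For $k\ge0$ put $k^-=\max(0,k-D+1)$. There are polynomials $f_k\in\cP_{j-1}(2D,D+k)$ such that, for every $x\in G_{j-1}$,
\begin{equation}\label{eq:restrict}
f\bigl((x,\alpha x+b)+\lambda u(a),\lambda,a\bigr)=\sum_k(a_j-\alpha)^k\lambda^{k^-}f_k\bigl(x+\lambda u(a'),\lambda,a'\bigr).
\end{equation}
Consequently, $J_\sigma f(x,\alpha x+b)$ and the tuple $(J_{\sigma-k^-}f_k(x))_{k:\,k^-<\sigma}$ determine each other by explicit linear maps.
\end{lemma}

\begin{proof}
With new variables $\nu$ and $\eta$, expand
\[
f\bigl((X',\alpha X'+b+\nu u(a')),\,t,\,(a',\alpha+\eta)\bigr)=\sum_{i\ge0}\ \sum_{0\le h<D}\nu^i\eta^h g_{i,h}(X',t,a').
\]
Each factor of $\nu$ raises the degree in each variable of $a'$ by at most one, so $g_{i,h}\in\cP_{j-1}(D,D+i)$. Define
\[
f_k=\sum_{i+h=k}t^{\,i-k^-}g_{i,h}.
\]
In this sum $0\le i-k^-<D$, which gives the degree bounds. To obtain \eqref{eq:restrict}, substitute $X'=x+\lambda u(a')$, $t=\lambda$, $\eta=a_j-\alpha$ and $\nu=\lambda\eta$.
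\end{proof}

The degree of $f_k$ in $t$ is bounded independently of $k$. As a result, correcting errors on a subspace costs only an additive loss in the order.

\begin{corollary}\label{cor:subspace}
Let $f\in\cP_j(D,D)$ with $D\ge w$, and let $\sigma>12D$. From an array that agrees with $J_\sigma f$ on all but a $\delta$ fraction of $\Pi(\alpha,b)$, we can compute $J_{\sigma-12D}f$ on all of $\Pi(\alpha,b)$ in time $\poly(|G_j|)$.
\end{corollary}

\begin{proof}
For each $k$ with $k^-<\sigma-12D$, Lemma~\ref{lem:restrict} gives $J_{12D}f_k$ on all but a $\delta$ fraction of $G_{j-1}$. Since $12D\ge4(2D+w)$, Lemma~\ref{lem:decode} recovers $J_{4(2D+w)}f_k$ everywhere. Lemma~\ref{lem:interp}(a) then supplies the jets of $f_k$ of any order we need, and \eqref{eq:restrict} assembles them into $J_{\sigma-12D}f$.
\end{proof}

\subsubsection{Predicting One Corner of a Cube}

The next lemma is a variant of learning from a distinguisher \cite{IW,CIKK}. Its proof uses Levin's argument for the XOR lemma \cite{Levin}.

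\begin{lemma}\label{lem:predict}
For each constant $\eta\in(0,1)$ there are an explicit list $\cN$ of $2^{O(\log^2s)}$ linear maps from functions $g\colon\F_2^R\to\F_2$ to $\bits^n$, and a randomized algorithm with small running time, such that the following holds. The algorithm receives $\Phi$, a point $z$, and the values of $g$ at all points other than $z$. If $\Phi$ avoids $\{N(g):N\in\cN\}$, it outputs $g(z)$ with probability at least $1-\eta$ over its coins and a uniform $z$.
\end{lemma}

\begin{proof}
Write bits as signs. Put $\eta'=\eta/20$, and choose $m=O(\log s)$ with $(1-\eta')^m<s^{-2}$. Fix distinct $v_1,\dots,v_n\in\F_2^R$. For $\vec z\in(\F_2^R)^m$, let $\chi(\vec z)=\prod_lg(z_l)$, and let $\vec z+v$ denote the result of adding $v$ to every $z_l$. The list $\cN$ has one map for each $\vec z$, with output
\[
\bigl(\chi(\vec z+v_1),\dots,\chi(\vec z+v_n)\bigr).
\]

\emph{A good prediction rule exists.}
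The circuit $\Phi$ rejects these outputs and accepts a uniform string with probability at least $1/s$. Replace the coordinates by uniform signs one at a time. For some $i$, the acceptance probability changes by at least $1/(sn)\ge s^{-2}$. After shifting $\vec z$ by $v_i$, this says that $|\Ex[h(\vec z)\chi(\vec z)]|\ge s^{-2}$, where
\[
h(\vec z)=\Ex_{r\in\{\pm1\}^n}\bigl[r_i\,\Phi\bigl(\chi(\vec z+v_i+v_1),\dots,\chi(\vec z+v_i+v_{i-1}),r_i,\dots,r_n\bigr)\bigr].
\]
Here $\Phi$ still takes values in $\bits$. Define
\[
T_l(z_1,\dots,z_l)=\Ex_{z_{l+1},\dots,z_m}\Bigl[h(\vec z)\prod_{l'>l}g(z_{l'})\Bigr],\qquad\mu_l=\max|T_l| .
\]
Then $T_{l-1}(\pi)=\Ex_z[T_l(\pi,z)g(z)]$ and $s^{-2}\le\mu_0\le\dots\le\mu_m\le1$. By the choice of $m$, some $l$ has $\mu_{l-1}\ge(1-\eta')\mu_l$. Choose a prefix $\pi$ and a sign $e$ with $eT_{l-1}(\pi)=\mu_{l-1}$. The quantity $\mu_l-eT_l(\pi,z)g(z)$ is nonnegative and has mean at most $\eta'\mu_l$. Thus, for all but a $2\eta'$ fraction of $z$,
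\begin{equation}\label{eq:margin}
eT_l(\pi,z)g(z)\ge\mu_l/2\ge s^{-2}/2 .
\end{equation}

\emph{Finding a good rule.}
For now, allow access to all of $g$. Call each tuple $(i,l,\pi,e)$ a \emph{rule}. There are $2^{O(\log^2s)}$ rules. Draw $s^5$ independent samples $(\vec z,r)$, shared by all rules. A rule estimates its $T_l(\pi,z)$ by averaging over the samples, with their first $l$ coordinates replaced by $(\pi,z)$. It predicts the sign of $e$ times the estimate.

By Hoeffding's inequality, with probability $1-o(1)$ the estimates for all rules and all $z$ have error less than $s^{-2}/2$. By \eqref{eq:margin}, some rule then errs on at most a $2\eta'$ fraction of points. Draw $s$ further random points, and choose the first rule that makes the fewest mistakes on them. By Hoeffding's inequality again, the chosen rule errs on at most a $4\eta'$ fraction of points, with probability $1-o(1)$.

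\emph{Omitting $g(z)$.}
Let $Z$ be the set of all points $x+v_i+v_{i'}$, where $i,i'\le n$ and $x$ is a coordinate of a sample, one of the $s$ further points, or a coordinate of the chosen rule's prefix. Then $|Z|\le s^8$, and $Z$ does not depend on $z$. So $z\in Z$ with probability at most $1/s$.

The actual algorithm discards every rule whose mistakes cannot be counted without reading $g(z)$, and selects among the rest as above. If $z\notin Z$, it selects the same rule. Evaluating that rule at $z$ reads only points of $Z$ and points $z+v_i+v_{i'}$ with $i'<i$, all different from $z$. In any case where it cannot proceed, the algorithm guesses. Its error is at most $4\eta'+1/s+o(1)\le\eta$.
\end{proof}

\subsection{The Generator: Proof of Theorem~\ref{thm:gen}}

We construct a generator and a reconstruction algorithm for $\cP_j(D_j,D_j)$, where $D_j=(8s)^{d-j}D$, by induction on $j$. The generator will have at most $\Omega_j|G_j|D_j^{j+1}$ outputs. For $j=0$ it is empty, and the reconstruction reads all $p$ entries.

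Let $j\ge1$. From here on, write $D$ for $D_j$ and $D'=8sD$ for $D_{j-1}$. Identify the second factor of $G_j=G_{j-1}\times G_{j-1}$ with $\F_2^\ell$, where $R\le\ell\le s/2$. Fix a set $\Sigma\subseteq\K$ of $s^{R+2}$ slopes, and put
\[
\sigma_r=12D(\ell+1-r)\qquad(0\le r\le\ell).
\]
Note that $\sigma_0+2D\le D'$. We use Lemma~\ref{lem:predict} with $\eta=c_0\delta/2$.

\paragraph{The generator.}
It has two kinds of outputs.
\begin{enumerate}
\item For each $r<\ell$, encode the jet $J_{\sigma_r}f(x)$ with a Justesen code, separately for each $x\in G_j$. The encodings have $O(sD'^{\,j+1})$ bits. Each bit position defines a Boolean function on $G_j$. A \emph{cube} is a subset of $G_j$ obtained by varying $R$ of the last $\ell$ binary coordinates and fixing everything else. Apply all maps in $\cN$ to the restriction of each of these functions to each cube.
\item For each $\alpha\in\Sigma$, $b\in G_{j-1}$ and $k<\sigma_0+D$, take the polynomial $f_k\in\cP_{j-1}(D',D')$ of Lemma~\ref{lem:restrict}. Apply the generator of level $j-1$ to its table.
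\end{enumerate}
By Lemma~\ref{lem:restrict}, an entry of the table of $f_k$ is a linear function of $J_{3D'}f(x,\alpha x+b)$. By Lemma~\ref{lem:interp}(a), every jet of $f$ used here is a linear function of at most $p^{j+1}$ entries of the table of $f$. So all outputs are explicit $\F_2$-linear functions of that table.

There are $O(s^{R+2}|\cN||G_j|D'^{\,j+1})$ outputs of the first kind. The number of the second kind is at most
\[
|\Sigma|\,|G_{j-1}|\,D'\cdot\Omega_{j-1}|G_{j-1}|D'^{\,j}=|\Sigma|\,\Omega_{j-1}|G_j|D'^{\,j+1}.
\]
We may therefore take
\[
\Omega_j=(8s)^{j+1}s^{R+2}\bigl(O(|\cN|)+\Omega_{j-1}\bigr).
\]
This recurrence involves neither $D$ nor $p$. Since $d\le\log s$, it bounds $\Omega_d$ by a small integer $\Omega^*$ that depends only on $s$.

\paragraph{The reconstruction.}
Choose $\alpha\in\Sigma$ and $b_0\in\F_2^\ell$ uniformly. For every $b'$ at Hamming distance less than $R$ from $b_0$, recursively reconstruct the tables of all the $f_k$ on $\Pi(\alpha,b')$. Repeat each recursive call $s$ times and take the most frequent answer. There are at most $s^RD'$ tables, so all are correct with probability $1-o(1)$. They give $J_{\sigma_0}f$ on these subspaces.

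Next, treat each target $b\in\F_2^\ell$ separately. Let $b_r$ agree with $b$ in the first $r$ bits and with $b_0$ in the rest. For $r=0,1,\dots,\ell$ we maintain the following data:
\begin{center}
$J_{\sigma_r}f$ on $\Pi(\alpha,b')$, for every $b'$ at distance less than $R$ from $b_r$.
\end{center}

To pass from $r$ to $r+1$, consider each $b'$ at distance exactly $R$ from $b_r$. Let $P$ be the set of positions where they differ. For a point of $\Pi(\alpha,b')$, take the cube through it that varies the positions in $P$. Every other corner of this cube lies on a subspace that we already know. So we can predict each bit of the encoded jet by Lemma~\ref{lem:predict}, and then decode the Justesen code. Do this at every point of $\Pi(\alpha,b')$, with fresh coins. Then apply Corollary~\ref{cor:subspace} to obtain $J_{\sigma_{r+1}}f$ on that subspace.

After truncating the old jets, we know $J_{\sigma_{r+1}}f$ for every $b'$ within distance $R$ of $b_r$. This includes every $b'$ at distance less than $R$ from $b_{r+1}$, as required. At the end we have $J_{12D}f$ on $\Pi(\alpha,b)$.

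As $b$ varies, these subspaces partition $G_j$. Truncate the resulting array to order $4(D+w)$, apply Lemma~\ref{lem:decode}, and output the jets of order $2D$.

\paragraph{Correctness.}
Fix $r$ and $P$. For $x\in G_j$, let $e(x)$ be the probability that the jet at $x$ is predicted wrongly when the other corners of its cube are given correctly. By Lemma~\ref{lem:predict}, the expected fraction of wrong bits, averaged over $x$, is at most $\eta$. Hence $\Ex_x e(x)\le\eta/c_0=\delta/2$.

Let $\alpha\in\Sigma$ and $b'\in G_{j-1}$ be uniform and independent. A nonzero character $(\xi',\xi'')$ of $G_j$ survives averaging over $\Pi(\alpha,b')$ only if $\xi'+\alpha\xi''=0$, which holds for at most one $\alpha$. By Parseval's identity, the average of $e$ on $\Pi(\alpha,b')$ has variance at most $1/|\Sigma|$. The independent coins add at most $1/|G_{j-1}|\le1/|\Sigma|$ to the variance of the fraction of wrong predictions. By Chebyshev's inequality, that fraction exceeds $\delta$ with probability at most $8/(\delta^2|\Sigma|)$.

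Now let the target $b$ be uniform. For each $r$ and $P$, the point $b'$ visited by the algorithm is uniform and independent of $\alpha$. There are at most $s^{R+1}$ pairs $(r,P)$. Until the first step with too many wrong predictions, all data supplied to the predictor are correct, provided the recursive calls succeeded. So the computation for $b$ fails with probability at most
\[
o(1)+\frac{8s^{R+1}}{\delta^2|\Sigma|}=o(1).
\]
By Markov's inequality, with probability at least $2/3$ it fails for at most a $\delta$ fraction of targets. In that case the final decoding returns the correct table.

\paragraph{Complexity.}
Only the recursive calls read the table, and the positions they read depend only on the coins. Each level makes a small number of recursive calls, and each of their queries costs at most $p^{j+1}$ queries at the current level. The other work at each level is feasible. There are $d$ levels, so the total number of queries is small and the total time is feasible. \qed

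\section{A High-Rate Code with Local Multiplication}\label{sec:code}

\subsection{Reduced Polynomials}

Write $G=G_d$. Let $W(A,B)\subseteq\cP_d(A,B)$ consist of the polynomials that have degree less than $p$ in each $X_\nu$. Define two grids:
\[
\mathcal G(A,B)=G\times S_A\times S_B^d,\qquad \mathcal G^+(A,B)=G\times S_{A+w}\times S_{B+A+w}^d .
\]

\begin{lemma}\label{lem:W}
Let $w\le A\le B\le p/(2^{12}d)$.
\begin{enumerate}
\item[(a)] Taking values $f[x,t,a]$ is a linear bijection from $W(A,B)$ to $\F^{\mathcal G(A,B)}$.
\item[(b)] Every value of $f\in W(A,B)$, and every jet of order at most $p/(2^{10}d)$, is an explicit linear function of at most $p^{2d+3}$ values on $\mathcal G^+(A,B)$.
\item[(c)] There is an explicit bilinear map $*\colon W(A,B)^2\to W(3A,3B)$ such that $(f*f')[x,t,a]=f[x,t,a]\,f'[x,t,a]$ for all $(x,t,a)\in G\times\K^{d+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
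For (a), the dimensions agree, so it suffices to prove injectivity. Suppose all the values vanish. For fixed $(t,a)\in S_A\times S_B^d$, the polynomial $f(\cdot,t,a)$ vanishes on a translate of $\K^w$ and has individual degrees less than $p$. So it is zero. Each of its coefficients, as a polynomial in $(t,a)$, then vanishes on $S_A\times S_B^d$, and is also zero.

Part (b) combines the two parts of Lemma~\ref{lem:interp}.

For (c), the relation $X_\nu^p=X_\nu+t\,u_\nu(a)$ holds at every point $X=x+\zeta t\,u(a)$. Let $f*f'$ be the product $ff'$ reduced by these relations. Exponents in $ff'$ are at most $2p-2$, so one substitution per variable suffices. The degrees in $t$ and in each $a_l$ increase by at most $w$ in total.
\end{proof}

\subsection{The Code: Proof of Theorem~\ref{thm:code}}

\paragraph{Parameters.}
Take $\Omega^*$ from Theorem~\ref{thm:gen}. Choose, in this order,
\[
\Omega=2s^2\Omega^*,\quad\eps=\frac1{4s^9\Omega},\quad A=s/\eps,\quad B=A^2,\quad A'=s^2B,\quad B'=s^4B .
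\]
Let $p$ be the least power of two with $p\ge s^{R+3}(8s)^dB'$. All these integers are small.

Put $U=\mathcal G^+(A',B')$, and let $C$ consist of the vectors of values on $U$ of the polynomials in $W(A',B')$. Then $|U|\le p^{w+d+1}$ is feasible, and $\dim C=|G|A'B'^{\,d}$.

A \emph{block} is a tuple $e=(e_0,\dots,e_d)$ of nonnegative integers with $e_0\le A'/A-3$ and $e_l\le B'/B-3$ for $l\ge1$. Let $I$ consist of one copy of $\mathcal G(A,B)$ for each block. Let $I^+$ consist of one copy of $\mathcal G^+(A,B)$ for each block.

\paragraph{Rate.}
We have $|I|=|G|(A'-2A)(B'-2B)^d\ge2^w$. Moreover,
\begin{align*}
\frac{|I|}{|U|}&=\frac{A'-2A}{A'+w}\Bigl(\frac{B'-2B}{B'+A'+w}\Bigr)^d\ge1-\frac{2d+3}{s^2}\ge1-\frac1{2s},\\
\frac{|I^+|}{|I|}&=\Bigl(1+\frac wA\Bigr)\Bigl(1+\frac{A+w}B\Bigr)^d\le\exp\Bigl(\frac{w+2d}A\Bigr)\le1+\eps .
\end{align*}
Also $|I|\le(1-2s^{-4})\dim C$, so $|I^+|\le\dim C$. Identify $I^+$, in lexicographic order, with an initial segment of $\mathcal G(A',B')\subseteq U$. Padding with zeros and applying Lemma~\ref{lem:W}(a) defines $\Enc$.

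\paragraph{Multiplication.}
For $y\in\F^I$, let $f_e\in W(A,B)$ interpolate block $e$ of $y$. Define block $e$ of $Ey$ to be the values of $f_e$ on $\mathcal G^+(A,B)$. Write $|e|=e_0+\dots+e_d$ and
\[
\pi^e(t,a)=\prod_{\mu\in S_A}(t-\mu)^{e_0}\ \prod_{l=1}^d\ \prod_{\mu\in S_B}(a_l-\mu)^{e_l}.
\]
Given $y$ and $y'$, with interpolants $f_e$ and $f'_e$, form
\[
h_\theta=\sum_e\theta^{-|e|}\,\pi^e\cdot(f_e*f'_e).
\]
Lemma~\ref{lem:W}(c) and the range of $e$ give $h_\theta\in W(A',B')$. At a point of $U$,
\[
h_\theta[x,t,a]=\sum_e\theta^{-|e|}\pi^e(t,a)\,f_e[x,t,a]\,f'_e[x,t,a].
\]
Express the last two factors through $Ey$ and $Ey'$ by Lemma~\ref{lem:W}(b). The resulting formula defines $M_\theta$. Each coordinate has $p^{O(d)}$ monomials, which is a small number. By construction, $M_\theta(Ey,Ey')$ is the codeword of $h_\theta$.

By repeated division in $t$ and in each $a_l$, every $h\in W(A',B')$ has a unique expansion
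\[
h=\sum_v\pi^v\,[h]_v,\qquad[h]_v\in W(A,B),
\]
where $v$ ranges over tuples of nonnegative integers. The map $\Dec_\theta$ interpolates $h$ from the coordinates in $\mathcal G(A',B')$. In block $e$, it outputs the values of $\theta^{|e|}[h]_e$ on $\mathcal G(A,B)$.

Since $f_e*f'_e\in W(3A,3B)$, its expansion involves only $v\in\{0,1,2\}^{d+1}$. As $\pi^e\pi^v=\pi^{e+v}$, we obtain
\[
\theta^{|e|}[h_\theta]_e=\sum_{v\in\{0,1,2\}^{d+1},\ v\le e}\theta^{|v|}\,[f_{e-v}*f'_{e-v}]_v .
\]
This is a polynomial in $\theta$ of degree at most $2d+2$, and its coefficients are bilinear in $(y,y')$. Every $\pi^v$ with $v\ne0$ vanishes on $\mathcal G(A,B)$. So the constant term $[f_e*f'_e]_0$ has the same values there as $f_e*f'_e$. These values form block $e$ of $y\odot y'$, which proves \eqref{eq:mult}.

\paragraph{Reconstruction.}
Apply Theorem~\ref{thm:gen} with $D=B'$. A codeword $c$ corresponds to a unique $f\in W(A',B')\subseteq\cP_d(D,D)$. By Lemma~\ref{lem:W}(b), each entry of the table of $f$ is an explicit linear function of a small number of coordinates of $c$. Each output of the generator is thus an $\F_2$-linear function of $c$, and can be written as $\Tr(\Lambda c)$ with $\Lambda$ linear over $\F$. These maps form $\cL$, and
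\[
|\cL|\le\Omega^*|G|B'^{\,d+1}=s^2\Omega^*\dim C\le\Omega|I| .
\]

To sample $(V,\Rec)$, fix coins for $s^3$ independent runs of the reconstruction in Theorem~\ref{thm:gen}. Independently, choose $s^3$ uniform points of $G$. Put $\sigma=4(D+w)$. Let $V$ contain the coordinates of $c$ needed to answer the queries of these runs, and those needed to compute $J_\sigma f$ at the chosen points. This set is small and does not depend on $c$.

The procedure $\Rec$ takes the most frequent output of the runs and converts it to a vector $c'\in\F^U$ by Lemma~\ref{lem:interp}(a). It returns $c'$ if $c'\in C$ and the polynomial $f'$ of $c'$ satisfies $J_\sigma f'=J_\sigma f$ at all the chosen points. Otherwise it returns $\bot$.

If $\Phi$ avoids $H(c)$, the most frequent output is correct except with probability $2^{-\Theta(s^3)}$. This gives (R2).

Suppose that $c'\in C$ differs from $c$. By Lemma~\ref{lem:interp}(a), $J_\sigma(f-f')$ is not identically zero. By Lemma~\ref{lem:decode}, it is nonzero on more than a $\delta$ fraction of $G$. The chosen points are independent of $c'$, so they detect the difference except with probability $(1-\delta)^{s^3}$. This gives (R1).

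The same argument with $c'=0$ shows that, if $c\ne0$, some jet computed from $c|_V$ is nonzero, except with probability $(1-\delta)^{s^3}$. This gives (R3). For large $s$, the three error probabilities sum to at most $2^{-s^2}$. \qed

\end{document}
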